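# Yau's pinching problem in high dimensions: the globally pinched case

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all sufficiently large $n$, a closed simply connected Riemannian $n$-manifold with $\sec\ge1$ and $\mathrm{Scal}<n(n+2)$ is homeomorphic to $S^n$. This is the constant predicted in Yau's pinching problem, and it is sharp in even dimensions. In every dimension $n\ge3$, the same conclusion holds if $\sec\ge 1$ and the average scalar curvature is less than $n^2-1$.

## 1. Introduction

Yau [Y, Problem 12] asked whether $K_{\max}$ can be replaced by the normalized scalar curvature in the quarter-pinched sphere theorem. The standard sharp formulation [GX] asks whether a closed simply connected $n$-manifold with
$$K_{\min}>\frac{\mathrm{Scal}}{n(n+2)}\tag{Y}$$
is homeomorphic to $S^n$. Equality holds on $\mathbb{CP}^{n/2}$. As in the classical theorem, there is a *global* version, in which $K_{\min}$ is the minimum over $M$, and a stronger *pointwise* version.

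**Known results.** The following hold under pointwise pinching. I know of no better results under global pinching.

- The answer is yes for $n=4$ (Costa–Ribeiro [CR]) and for Einstein metrics (Xu–Gu [XG]).
- Gu and Xu [GX] proved a differentiable sphere theorem with $n^2-n+6$ in place of $n(n+2)$.
- Li [L2] reached $n^2-n+12$. Ge [Ge] upgraded his conclusion to diffeomorphism and showed that no larger constant forces nonnegative isotropic curvature.
- Li, Matinpour and Petersen [LMP] proved that, for $n\ge4$, a closed simply connected manifold satisfying (Y) with $\ge$ is a rational homology sphere or is homothetic to $\mathbb{CP}^{n/2}$. They point out that this does not exclude torsion.

Thus, when $\sec\ge1$, the known sphere theorems allow $\mathrm{Scal}$ to exceed $n(n-1)$ by $12$, while (Y) allows $3n$.

**Theorem A.** *There is $n_0$ with the following property. If $M$ is closed and simply connected of dimension $n\ge n_0$, with $\sec\ge1$ and $\mathrm{Scal}\le n(n+2)$, then $M$ is homeomorphic to $S^n$ or isometric to $\mathbb{CP}^{n/2}$. In particular, the global version of Yau's problem has an affirmative answer for $n\ge n_0$.*

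**Theorem B.** *Let $M^n$, $n\ge3$, be closed and simply connected, with $\sec\ge1$ and average scalar curvature $\overline{\mathrm{Scal}}$. Then*
$$\frac{\operatorname{Vol}M}{\operatorname{Vol}S^n}\ge1-\frac{\overline{\mathrm{Scal}}-n(n-1)}{2(n-1)}.$$
*If $\overline{\mathrm{Scal}}<n^2-1$, then $M$ is homeomorphic to $S^n$.*

The proof gives a very large $n_0$, which I have not computed. I do not settle the pointwise version, or the global version for $5\le n<n_0$.

**Method.** Our averaging step parallels an argument in Li's paper [L1] on $4\frac12$-positive curvature operators of the second kind. One writes down partial-trace inequalities that are all equalities on complex projective space. One then averages them, so that the Bianchi identity isolates the desired quantity with a sharp constant.

In §2 we apply such an averaging to the Jacobi operators of $R-I$, where $I$ is the curvature tensor of the unit sphere. Together with a bound on the operator of the second kind, this controls Gauss–Bonnet integrands (§3). That control shows that the volume of $M$ is not exponentially small relative to the sphere (§6). On the other hand, torsion in homology forces exponentially small volume (§5). This last step counts geodesics, in the spirit of Berger and Bott [BB].

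**Notation.** The symbols $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_1$ denote the Euclidean (Hilbert–Schmidt), operator and trace norms. The constants $C,c>0$ are absolute, and $o(\cdot)$ terms depend only on the dimension. We write $\omega_n=\operatorname{Vol}S^n$ and $V=\operatorname{Vol}M/\omega_n$.

## 2. The averaging argument

Let $T$ be an algebraic curvature tensor on $\mathbb R^d$. Write $T\ge0$ if $T(x,y,x,y)\ge0$ for all $x,y$. Define a self-adjoint operator on matrices by
$$(\tilde TX)_{ab}=\sum T_{iajb}X_{ij}.$$
On symmetric matrices this is, up to sign, the curvature operator of the second kind. On skew matrices, by the Bianchi identity, it is the usual curvature operator $X\mapsto\frac12\sum T_{abij}X_{ij}$. We have $\operatorname{Ric}T=\tilde T(1)$, and the Jacobi operator is $T_x=\tilde T(xx^{\top})$.

For a standard Gaussian vector $x$ and a skew matrix $B$, Wick's formula and the Bianchi identity give
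$$\mathbb E\operatorname{tr}(T_xT'_x)=\langle\operatorname{Ric}T,\operatorname{Ric}T'\rangle+\tfrac32\langle T,T'\rangle,\tag{1}$$
$$\mathbb E\,T(x,Bx,x,Bx)=\operatorname{tr}(\operatorname{Ric}T\cdot BB^{\top})+3\langle\tilde TB,B\rangle.\tag{2}$$

**Lemma 1.** *Let $A\ge0$ have scalar curvature $s$. Then:*

1. $|A|\le s$.
2. *On symmetric matrices, $\|\tilde A\|\le\|\operatorname{Ric}A\|$.*
3. *For unit vectors $y,z$, $\ |A(y,z,\cdot,\cdot)|\le C\sqrt d\,\|\operatorname{Ric}A\|$.*

*Proof.* Since $A_x\ge0$, we have $\mathbb E|A_x|^2\le\mathbb E(\operatorname{tr}A_x)^2=s^2+2|\operatorname{Ric}A|^2$. Combining this with (1) and $0\le\operatorname{Ric}A\le s/2$ proves the first claim.

If $X=\operatorname{diag}(x_i)$, then $|\langle\tilde AX,X\rangle|=|\sum A_{ijij}x_ix_j|\le\sum(\operatorname{Ric}A)_{ii}x_i^2$. This proves the second.

Sectional curvatures lie in $[0,\|\operatorname{Ric}A\|]$, so polarization gives $\|A(y,z,\cdot,\cdot)\|\le C\|\operatorname{Ric}A\|$. This proves the third. ∎

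For skew $B$ define the curvature tensor
$$(R_B)_{ijkl}=2B_{ij}B_{kl}+B_{ik}B_{jl}-B_{il}B_{jk}.$$
It satisfies $R_B\ge0$, $\operatorname{Scal}R_B=3|B|^2$, and
$$\tilde R_BX=\langle B,X\rangle B+B^{\top}(2X+X^{\top})B,\qquad\langle R_B,T\rangle=6\langle\tilde TB,B\rangle.\tag{3}$$
Complex projective space has curvature tensor $I+R_J$.

**Proposition 2.** *Let $\delta=d^{-1/10}$. Suppose $A\ge0$, $\operatorname{Scal}A\le3(d+1)$ and $\operatorname{Ric}A\le1/\delta$. Then*
$$A=\sum_i\lambda_iR_{B_i}+W,$$
*where the $B_i$ are orthonormal skew matrices, $\lambda_i>0$, $\sum\lambda_i\le(1+C\delta)d$, and $|W|\le C\delta^{1/4}d$.*

*Proof.* By (2), the eigenvalues of $\tilde A$ on skew matrices are at least $-1/(3\delta)$. Let $\lambda_1,\dots,\lambda_N$ be those exceeding $\delta d$, with orthonormal eigenvectors $B_i$. Lemma 1 and the equation $\lambda_iB_i=\tilde AB_i$ give
$$N\le C\delta^{-2},\qquad b:=\max\|B_i\|\le C\delta^{-2}d^{-1/2}=C\delta^3.$$

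Let $G(x)$ be the Gram matrix of $B_1x,\dots,B_Nx$. Since $A_x\ge0$,
$$\sum_iA(x,B_ix,x,B_ix)\le\|G(x)\|\operatorname{tr}A_x.\tag{4}$$
For $A=R_J$ and $B_1=J/\sqrt d$, this is an equality for every $x$.

We now average (4). We have $\mathbb EG=1$ and $\operatorname{Var}G_{ij}\le2|B_i^{\top}B_j|^2\le2b^2$. Also $\mathbb E(\operatorname{tr}A_x)^2\le3s^2$, where $s=\operatorname{Scal}A$. So (2) and Cauchy–Schwarz give
$$3\sum\lambda_i\le(1+\sqrt6\,Nb)s\le3(1+C\delta)d.$$

Put $S=\sum\lambda_iR_{B_i}$ and $W=A-S$. Lemma 1 gives $|A|,|S|,|W|\le Cd$. By (3), $\|\tilde W\|\le C\delta d$ on skew matrices. On symmetric matrices, $\|\tilde W\|\le\delta^{-1}+Cb^2d\le C\delta^{-4}$. Therefore
$$|\operatorname{Ric}A|,\ |\operatorname{Ric}W|\le C\delta d,\qquad|\langle S,W\rangle|\le C\delta d^2.$$

By Wick's formula, $\mathbb E\operatorname{tr}(A_xW_x^2)$ is a sum of 15 complete contractions of $A\otimes W\otimes W$. Each is at most $C\delta d^3$ in absolute value, for one of two reasons.

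- Some factors are contracted with themselves. Replace these by their Ricci tensors, and bound the result by the product of the three Euclidean norms.
- Each pair of factors shares two indices. The term is then the trace of a product of three $d^2\times d^2$ matrices, and is at most $2\|\tilde W\||W||A|$.

Hence
$$\mathbb E\operatorname{tr}(A_xW_x)\le(\mathbb E\operatorname{tr}A_x)^{1/2}\big(\mathbb E\operatorname{tr}(A_xW_x^2)\big)^{1/2}\le C\delta^{1/2}d^2.$$
By (1), $|W|^2=\langle A,W\rangle-\langle S,W\rangle\le C\delta^{1/2}d^2$. ∎

## 3. Two Pfaffian estimates

We work in the complex exterior algebra on orthonormal generators $\theta_1,\eta_1,\dots,\theta_d,\eta_d$. An element also denotes left multiplication by it, and $*$ denotes the adjoint. Let $\mathcal B$ extract the coefficient of $\theta_1\eta_1\cdots\theta_d\eta_d$. For matrices $X$ and curvature tensors $T$ put
$$[X]=\sum X_{ij}\theta_i\eta_j,\qquad[T]=\tfrac14\sum T_{ijkl}\theta_i\theta_j\eta_l\eta_k.$$
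Then $[I]=\frac12[1]^2$. In even dimensions, the Chern–Gauss–Bonnet integrand is $(2\pi)^{-d/2}\mathcal Be^{[R]}$.

The next lemma uses an anticommutator argument familiar from estimates for fermionic density matrices; compare [Chr].

**Lemma 3.** *If $\Phi$ has degree 4, then $|\Phi^k|\le k!\,(4|\Phi|)^k$.*

*Proof.* Let $M_p(N)$ be the best constant in $|\Phi\xi|^2\le M_p(N)|\Phi|^2|\xi|^2$, for $\Phi$ of degree $p$ and $\xi$ of degree $N$. Thus $M_1\le1$.

Call the generators $e_a$, and put $\Phi_a=e_a^*\Phi$ and $\Phi_{ab}=e_b^*\Phi_a$. Then
$$\langle\Phi\xi,\zeta\rangle=\frac1p\sum_a\langle\Phi_a\xi,e_a^*\zeta\rangle,\qquad\sum|\Phi_a|^2=p|\Phi|^2.$$
Cauchy–Schwarz gives $M_p(N)\le\frac{N+p}pM_{p-1}(N)$. For $p=3$, the anticommutation relations give
$$|\Phi\xi|^2=|\Phi|^2|\xi|^2-\sum_{a<b}|\Phi_{ab}^*\xi|^2+\sum_a|\Phi_a^*\xi|^2-|\Phi^*\xi|^2.$$
So $M_3(N)\le1+3M_2(N-2)\le1+3N/2$, and hence $M_4(N)\le(N+4)^2$. Apply this with $N=0,4,\dots,4k-4$. ∎

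**Proposition 4.** *Let $A\ge0$ on $\mathbb R^d$, with $\operatorname{Scal}A\le3(d+1)$. Let $U$ be symmetric with $\|U\|_1\le\tau$, and let $\alpha^2+\beta^2\le1$. Then*
$$\int_{\mathbb R}(1+|r|)e^{-r^2/2}\,\big|\mathcal B\exp(r[\alpha1+\beta U]+[A])\big|\,dr\le(d/e)^{d/2}\exp\Big(\frac{\tau^2}{2d}+o(d)\Big).$$

*Proof.* Let $\delta=d^{-1/10}$. Diagonalize $\operatorname{Ric}A=\operatorname{diag}(r_i)$, and let $D$ be diagonal with $D_{ii}=1/\max(1,\delta r_i)$. Multiply $\theta_i$ and $\eta_i$ by $D_{ii}^{1/2}$. This multiplies the top coefficient by $\det D\ge e^{-C\delta d}$. It replaces $1$ by $D$, does not increase $\|U\|_1$, and turns $A$ into a tensor to which Proposition 2 applies. We keep the names $U$ and $A$, and write $A=\sum\lambda_iR_{B_i}+W$.

For skew $B$ let $u=\frac12\sum B_{ij}\theta_i\theta_j$ and $u'=\frac12\sum B_{ij}\eta_i\eta_j$. Expanding the definition of $R_B$ gives
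$$[R_B]=\tfrac12[B]^2-2uu'=\tfrac12\sum_{l=1}^3X_l(B)^2,$$
where $X_1=[B]$, $X_2=u-u'$ and $X_3=\sqrt{-1}\,(u+u')$. The elements $X_l(B_i)$ are orthonormal, and they are orthogonal to $[D]$.

Take independent standard Gaussians $r\in\mathbb R$ and $z_i\in\mathbb R^3$. Then
$$\exp(r[\alpha D+\beta U]+[A])=\mathbb E_z\,e^{Q}e^{[W]},\qquad Q=r[\alpha D+\beta U]+\sum_{i,l}\sqrt{\lambda_i}\,z_{il}X_l(B_i).$$

Any element $Q$ of degree 2 is unitarily equivalent to $\sum b_i\theta_i\eta_i$ with $b_i\ge0$. The mean $\bar b=\frac1d\sum b_i$ is a multiple of the trace norm, so it is a norm on such elements. It satisfies $\bar b\le|Q|/\sqrt d$, and Maclaurin's inequality gives $|Q^l/l!|\le\binom dl\bar b^{\,l}$.

Put $\rho^2=\frac1d\sum\lambda_i|z_i|^2$ and $\sigma^2=r^2+\rho^2$. For our $Q$,
$$\bar b\le(\alpha^2r^2+\rho^2)^{1/2}+|\beta r|\tau/d\le\sigma\,(1+\tau^2/d^2)^{1/2}.$$
Now $\sigma^2/(1+C\delta)$ is at most a convex combination of $\chi^2$ variables with four degrees of freedom. So Stirling's formula gives $\|\sigma\|_{L^{d+1}}^2\le(1+o(1))d/e$. Hence, for $0\le l\le d$,
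$$\mathbb E(1+|r|)\bar b^{\,l}\le(d/e)^{l/2}e^{\tau^2/(2d)+o(d)}.$$

By Lemma 3, $|[W]^k/k!|\le(\varepsilon d)^k$ with $\varepsilon=C\delta^{1/4}$. Since $|\mathcal B(\xi\zeta)|\le|\xi||\zeta|$, the integral is at most $e^{\tau^2/(2d)+o(d)}$ times
$$\sum_k\binom d{2k}(d/e)^{d/2-k}(\varepsilon d)^k\le(d/e)^{d/2}(1+\sqrt{e\varepsilon})^d.$$
The last factor is $e^{o(d)}$. ∎

For odd-dimensional manifolds we also need an estimate with no loss. The following one is an equality for $R_J$.

**Proposition 5.** *If $d$ is even and $A\ge0$ on $\mathbb R^d$, then in any orthonormal basis*
$$|\mathcal Be^{[A]}|\le(d+1)!!\,\prod_i\big((\operatorname{Ric}A)_{ii}/3\big)^{1/2}.$$

*Proof.* The case $d=2$ is immediate. Let $d\ge4$, and assume by continuity that $A$ has positive sectional curvature. Put $r_i=(\operatorname{Ric}A)_{ii}$.

Pulling $A$ back by $P\in SL(d,\mathbb R)$ preserves $\mathcal Be^{[A]}$. The new scalar curvature is $\langle\tilde AH,H\rangle$, where $H=PP^{\top}$. If $h_1\ge h_2\ge\cdots$ are the eigenvalues of $H$, this is at least a positive multiple of $h_1h_2\ge h_1^{1-1/(d-1)}$. So it attains a minimum.

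At the minimum, the pulled-back tensor has Ricci tensor $\rho\cdot1$ for some $\rho>0$. Comparison with the diagonal choice $H_{ii}\propto r_i^{-1/2}$ gives $\rho\le(\prod r_i)^{1/d}$. It therefore suffices to treat the case $\operatorname{Ric}A=\rho\cdot1$.

Let $H_i$ be an orthonormal eigenbasis of $\tilde A$ on symmetric matrices, with eigenvalues $\kappa_i$. Lemma 1 gives $|\kappa_i|\le\rho$. The Bianchi identity gives
$$\sum\kappa_i[H_i]^2=\tfrac12\sum(A_{iajb}+A_{jaib})\,\theta_i\theta_a\eta_b\eta_j=3[A].$$
For $\xi$ of bidegree $(k,k)$ in $(\theta,\eta)$, the anticommutation relations give
$$\sum_i|[H_i]\xi|^2=\tfrac12(d-k)(d-k+1)|\xi|^2-\tfrac12\Big|\sum_a\theta_a^*\eta_a\xi\Big|^2.$$
In the same way, $\sum_i|[H_i]^*\xi|^2\le\frac12k(k+1)|\xi|^2$. Apply Cauchy–Schwarz to $3\langle[A]\xi,\zeta\rangle=\sum\kappa_i\langle[H_i]\xi,[H_i]^*\zeta\rangle$. This yields
$$|[A]\xi|\le\frac\rho6\sqrt{(d-k)(d-k+1)(k+2)(k+3)}\;|\xi|.$$
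Multiplying over $k=0,2,\dots,d-2$ gives
$$|\mathcal Be^{[A]}|\le(\rho/6)^{d/2}\frac{(d+1)!}{(d/2)!}=(d+1)!!\,(\rho/3)^{d/2}.\qquad∎$$

## 4. Jacobi fields

From now on, $M^n$ is closed and simply connected with $\sec\ge1$. Put $A=R-I\ge0$ and $s=\operatorname{Scal}A$. The hypothesis of Theorem A is $s\le3n$. The symbol $\mathbb E$ now denotes the average over the unit tangent bundle, which is invariant under the geodesic flow.

Along a unit-speed geodesic $\gamma$, let $A(u)\ge0$ be the matrix of $A_{\gamma'(u)}$ in a parallel frame of $\gamma'^\perp$. Put $q(u)=\operatorname{tr}A(u)$. Define
$$Y''+(1+A(u))Y=0,\qquad Y(0)=0,\quad Y'(0)=1,\qquad Z(u)=\cos u\;Y-\sin u\;Y'.$$

Fix $0<t<\pi$. The Dirichlet operator $\mathcal D=-d^2/du^2-1$ on $[0,t]$ is positive. Its inverse $G$ has kernel $\sin u\sin(t-u')/\sin t$ for $u\le u'$. On $L^2([0,t];\mathbb R^{n-1})$ define
$$K=A^{1/2}GA^{1/2}\ge0,\qquad L\phi=(\sin t)^{-1/2}\int_0^t\sin u\;A(u)^{1/2}\phi(u)\,du.$$
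Let $\mu_i$ be the eigenvalues of $K$, and put
$$\tau_0=\operatorname{tr}K=\int_0^t\frac{\sin u\sin(t-u)}{\sin t}\,q(u)\,du,\qquad\tau_1=|L|^2=\int_0^t\frac{\sin^2u}{\sin t}\,q(u)\,du.\tag{5}$$

The next lemma contains the Birman–Schwinger principle and the Gelfand–Yaglom formula.

**Lemma 6.** *The index of $\gamma|_{[0,t]}$ is the number of $\mu_i>1$. At time $t$,*
$$\det Y=\sin^{n-1}t\,\det(1-K),$$
*and $ZY^{-1}=L(1-K)^{-1}L^*$ if $Y$ is invertible.*

*Proof.* The index form is the quadratic form of $\mathcal D-A$, and $G^{1/2}AG^{1/2}$ has the same nonzero spectrum as $K$. This gives the index.

Replace $A$ by $zA$, with $z$ small. Let $S(\cdot,u)$ be the Jacobi matrix that vanishes at $u$ with derivative $1$. The kernel of $(\mathcal D-zA)^{-1}$ on the diagonal is $Y(u)Y(t)^{-1}S(t,u)$. Also $\partial_zY(t)=-\int_0^tS(t,u)A(u)Y(u)\,du$. Therefore
$$\partial_z\log\det Y(t)=-\operatorname{tr}\big(A(\mathcal D-zA)^{-1}\big)=\partial_z\log\det(1-zK).$$
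Both determinants are entire in $z$, so the determinant formula follows.

Finally, $X(u)=Y(u)Y(t)^{-1}$ solves $X=\sin u/\sin t+GAX$, and $Z(t)=\int_0^t\sin u\;AY\,du$. Solve the first equation for $A^{1/2}X$ and substitute into the second. ∎

Let $F(U)$ be a linear combination of minors of $U$, including the empty minor $1$. Then $\det Y\cdot F(ZY^{-1})$ is a polynomial in $Y$ and $Z$. So it makes sense at conjugate points too.

**Lemma 7.** *For such $F$,*
$$|\det Y\cdot F(ZY^{-1})|\le\sin^{n-1}t\;e^{\tau_0/e}\sup\{|F(U)|:U=U^{\top},\ \|U\|_1\le\tau_1\}.$$

*Proof.* By continuity in $t$, assume $Y$ is invertible. Let $\ell_i$ be the images under $L$ of an orthonormal eigenbasis of $K$, so that $\sum|\ell_i|^2=\tau_1$. Minors are affine along rank-one directions. Hence
$$\Big(\prod_{i\le N}x_i\Big)\,F\Big(\sum_{i\le N}\ell_i\ell_i^{\top}/x_i\Big)$$
is affine in each $x_i$. Its modulus at $x_i=1-\mu_i$ is therefore at most its largest modulus at the vertices $x_i=\pm\max(1,\mu_i)$.

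At a vertex, the argument of $F$ has trace norm at most $\tau_1$, and $\prod|x_i|\le e^{\tau_0/e}$. Let $N\to\infty$ and use Lemma 6. ∎

**Lemma 8.** *Suppose $s\le3n$. Then $\mathbb Eq^j\le3^jj!$ for all $j$. Moreover, there is an absolute constant $t_*\in(\pi/2,\pi)$ such that, for large $n$ and $0<t\le t_*$,*
$$\mathbb E\Big[(1+\tau_1)^3\exp\Big(0.37\,\tau_0+\frac{\tau_1^2}{2(n-1)}\Big)\Big]\le C.$$

*Proof.* In an eigenbasis of $\operatorname{Ric}A$, a unit vector $v$ has $q=\sum_{i<j}A_{ijij}(v_i^2+v_j^2)$. The coefficients are nonnegative, with sum at most $3n/2$. So $y=2q/(3n)$ lies in $[0,1]$. For increasing convex $\Phi$, Jensen's inequality gives
$$\mathbb E\Phi(y)\le\mathbb E\Phi(v_1^2+v_2^2)=\Big(\frac n2-1\Big)\int_0^1\Phi(y)(1-y)^{n/2-2}dy.\tag{6}$$
Taking $\Phi(y)=y^j$ proves the first claim.

The two weights in (5) have total masses $\frac12(1-t\cot t)$ and $\frac12(t/\sin t-\cos t)$. These increase with $t$, and equal $1/2$ and $\pi/4$ at $t=\pi/2$. We have $(1+\tau_1)^3\le Ce^{\tau_1/1000}$, and
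$$0.37\cdot\tfrac34+\tfrac1{1000}\cdot\tfrac{3\pi}8<0.28,\qquad\tfrac12\big(\tfrac{3\pi}8\big)^2<0.70.$$
Choose $t_*$ slightly larger than $\pi/2$, and apply Cauchy–Schwarz to $\tau_1^2$. For large $n$, the quantity to be averaged is then at most $C\exp\int_0^tf_u(y(u))\,du$. Here each $f_u$ is a nonrandom combination of $y$ and $y^2$ with nonnegative coefficients, and
$$f(y):=\int_0^tf_u(y)\,du\le n(0.28y+0.70y^2).$$

All the $y(u)$ have the same law, and all the $f_u$ are increasing. So for $a\ge0$,
$$\mathbb E\Big(\int f_u(y(u))du-f(a)\Big)_+\le\int\mathbb E\big(f_u(y)-f_u(a)\big)_+du=\mathbb E\big(f(y)-f(a)\big)_+.$$
For $x\ge0$ we have $e^x=1+x+\int_0^\infty(x-b)_+e^b\,db$. It follows that $\mathbb E\exp\int f_u(y(u))du\le\mathbb Ee^{f(y)}$.

The function $-\log(1-y)/(2y)$ is convex. Its tangent at $1/2$ takes the values $2\log2-1>0.29$ at $0$ and $1$ at $1$. Hence $-\frac12\log(1-y)\ge0.29y+0.71y^2$. Now (6) gives
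$$\mathbb Ee^{f(y)}\le\frac n2e^4\int_0^1e^{-ny/100}dy\le C.\qquad∎$$

## 5. Counting geodesics

Almost every pair $(p,p')\in M\times M$ is nonconjugate. For such a pair, let $N_j$ be the number of geodesics of index $j$ from $p$ to $p'$. The loop space $\Omega M$ has the homotopy type of a CW complex with $N_j$ cells of dimension $j$ [Mi, Theorem 17.3]. Geodesics longer than $\pi$ have index at least $n-1$, so $N_j$ is finite for $j\le n-2$.

Let $\langle\cdot\rangle$ denote the mean over $M\times M$. For a function $\Phi$ of geodesic segments, the area formula for the exponential map gives
$$V\Big\langle\sum_{\gamma:\,p\to p'}\Phi(\gamma)\Big\rangle=\frac{\omega_{n-1}}{\omega_n}\int_0^\infty\mathbb E\big[\Phi(\gamma|_{[0,t]})\,|\det Y(t)|\big]dt.\tag{7}$$
Here $\omega_n/\omega_{n-1}=\int_0^\pi\sin^{n-1}t\,dt\ge2/n$. By Lemma 6, the sign of $\det Y$ is $(-1)^{\mathrm{ind}}$. Put $h(t)=\frac12(\sin t-t\cos t)$.

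**Proof of Theorem B.** Since $\Omega M$ is connected, $N_0-N_1\le1$. We claim that
$$\mathbf 1_{\{\mathrm{ind}\le1\}}\prod(1-\mu_i)\ge1-\tau_0.$$
For index $0$ this is the Weierstrass product inequality. For index $1$ the product is at least $1-\max\mu_i$. For higher index the right side is negative.

Let $\bar s$ be the mean of $s$. Then $\mathbb E\tau_0=\bar s\,h(t)/(n\sin t)$. So (7) and an integration by parts give
$$V\ge\frac{\omega_{n-1}}{\omega_n}\int_0^\pi\Big(\sin^{n-1}t-\frac{\bar s}n\,h(t)\sin^{n-2}t\Big)dt=1-\frac{\bar s}{2(n-1)}.$$
If $\bar s<n-1$, then $V>1/2$. Bishop's inequality then forces $\operatorname{diam}M>\pi/2$. By Grove–Shiohama [GS], a closed manifold with $\sec\ge1$ and diameter greater than $\pi/2$ is homeomorphic to a sphere. ∎

For the rest of the paper, assume that **$s\le3n$, $M$ is a rational homology sphere, and $n$ is large**. Put $m=\lfloor n/4\rfloor$.

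We have $h\le\pi/2$ on $[0,\pi]$. Also
$$h\sin t=\tfrac14(1-\cos2t-t\sin2t)\le0.9.$$
Indeed, this function decreases on $[3\pi/4,\pi]$, and for $t\le2.4$ it is at most $\frac14(1+\sqrt{1+t^2})\le0.9$.

At index $0$ we have $|\det Y|\le\sin^{n-1}t$. At index $j\ge1$, the AM–GM inequality gives $|\det(1-K)|\le(\tau_0/j)^j$. Jensen's inequality and Lemma 8 give $\mathbb E\tau_0^j\le(3h/\sin t)^jj!$. Since $j!\le ej(j/e)^j$, we obtain
$$\mathbb E\big[|\det Y(t)|\,\mathbf 1_{\{\mathrm{ind}=j\}}\big]\le5j\,(2.7/e)^j\sin^{n-2j}t,\qquad1\le j\le n/2.\tag{8}$$

The rational homology of $\Omega M$ vanishes in degrees $0<j<n-1$. The cellular chain complex therefore gives
$$\Big|\sum_{j<m}(-1)^jN_j-1\Big|\le N_m.\tag{9}$$

**Proposition 9.** *If $V\ge e^{-n/1000}$, then $M$ is homeomorphic to $S^n$.*

*Proof.* Note that $\frac14\log(e/2.7)>0.0016$. By (7) and (8),
$$\langle N_m+\dots+N_{2m}\rangle\le Cn^3(2.7/e)^m/V<1.$$
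So some nonconjugate pair has $N_j=0$ for $m\le j\le2m$.

Fix a prime $\ell$ and put $H^j=H^j(\Omega M;\mathbb F_\ell)$. Then $H^j=0$ for $m\le j\le2m$. By (9),
$$\sum_{j<m}(-1)^j\dim H^j=1.\tag{10}$$

The algebra $H^*$ is a connected graded-commutative Hopf algebra of finite type. By Borel's theorem [MM, Theorem 7.11], it is a tensor product of algebras with one generator. Each factor is polynomial, exterior on a generator of odd degree, or truncated at a height that is a power of $\ell$. In the last case the generator has even degree unless $\ell=2$. Thus every nontrivial finite-dimensional factor has Euler characteristic divisible by $\ell$.

Let $H'$ be the product of the factors whose generators have degree less than $m$. Suppose $H'$ contained a nonzero monomial of degree at least $m$. Deleting generators one at a time would give a nonzero monomial with degree in $[m,2m)$, which is impossible. Hence $H'=H^{<m}$. Euler characteristic is multiplicative, so (10) forces $H'=\mathbb F_\ell$.

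Thus $H^j=0$ for $0<j\le2m$ and every prime $\ell$. The integral homology of $\Omega M$ is finitely generated in these degrees, so it vanishes there. By the Hurewicz theorem, $M$ is $(2m+1)$-connected. Since $2m+1\ge\lfloor n/2\rfloor$, Poincaré duality shows that $M$ is a homotopy sphere. By Smale's theorem [Sm], it is homeomorphic to $S^n$. ∎

## 6. The volume is not exponentially small

**Proposition 10.** *Under the standing assumptions, $V\ge e^{-o(n)}$.*

We use $\omega_n=e^{o(n)}(2\pi e/n)^{n/2}$ throughout.

### Even dimensions

Since $e^{[I]}$ is the Gaussian average of $e^{r[1]}$, Proposition 4 gives $|\mathcal Be^{[R]}|\le(n/e)^{n/2}e^{o(n)}$. By Chern–Gauss–Bonnet,
$$2=\chi(M)\le e^{o(n)}V.$$

### Odd dimensions

Here we replace the Gauss–Bonnet integrand by Chern's transgression form.

**Step 1: an integral identity.** On $E=TM\oplus\mathbb R\nu$, use the metric connection
$$\nabla_X\nu=X,\qquad\nabla_XX'=\nabla^M_XX'-\langle X,X'\rangle\nu.$$
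Its curvature is $A$, acting trivially on $\nu$. Identify the $\theta_i$ with an oriented orthonormal coframe, the $\eta_i$ with the dual frame, and $\eta_0$ with $\nu$.

For a unit section $\sigma$ of $E$ along a map into $M$, define the $n$-form
$$\psi(\sigma)=c_n\int_0^\infty e^{-r^2/2}\,\{\sigma\exp(r\nabla\sigma+[A])\}\,dr,\qquad c_n=(2\pi)^{-(n+1)/2}.$$
The braces extract the coefficient of $\eta_0\cdots\eta_n$. This is Chern's form [Ch], in the notation of Mathai and Quillen [MQ].

The form $\psi$ is closed. Indeed, for any section $\xi$, the element $\exp(-|\xi|^2/2+\nabla\xi+[A])$ is annihilated by $\nabla-\iota_\xi$. So its top coefficient is closed. Taking $\xi=r\sigma$ and integrating over $r$ gives $d\psi=\pm c_n\{e^{[A]}\}$. This is pulled back from an $(n+1)$-form on $M$, and so it vanishes. Since $n$ is odd, we also have $\psi(-\sigma)=\psi(\sigma)$.

Fix $p\in M$. On $S_pM\times[0,t_*]\times[0,\pi]$, consider the section
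$$\sigma(v,t,\varphi)=\cos(\varphi-t)\,\nu+\sin(\varphi-t)\,\gamma_v'(t).$$
It is parallel in $t$. Its $\varphi$-derivative is a unit vector orthogonal to $\sigma$ in the plane of $\nu$ and $\gamma'$. Its $v$-derivative is
$$\cos(\varphi-t)Y+\sin(\varphi-t)Y'=\alpha Y-\beta Z,\qquad\alpha=\frac{\sin\varphi}{\sin t},\quad\beta=\frac{\sin(\varphi-t)}{\sin t}.$$

Integrate $\psi(\sigma)$ over $S_pM$ and average over $p$. The result is a closed 1-form $a\,d\varphi+b\,dt$ on the rectangle $[0,t_*]\times[0,\pi]$, with $b(t,0)=b(t,\pi)$.

At $t=0$ the section sweeps out the unit sphere of $E_p$ once. With the appropriate orientation, $\int_0^\pi a(0,\varphi)d\varphi=1$. Stokes' theorem on the rectangle gives $\int_0^\pi a(t_*,\varphi)d\varphi=1$. Stokes' theorem on the triangle $0\le\varphi\le t\le t_*$ then gives
$$\Delta:=\int_0^{t_*}(a+b)(t,t)\,dt=1-\int_{t_*}^\pi a(t_*,\varphi)\,d\varphi+\int_0^{t_*}b(t,0)\,dt.\tag{11}$$

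We now write out the three integrands. Let $U=ZY^{-1}$, extended by zero on $\gamma'$ when needed. Evaluate $A$ at $\gamma(t)$, and let $A^\perp$ be its restriction to $\gamma'^\perp$. Put
$$k_n=c_n\omega_{n-1}=\frac1{\pi\,(n-2)!!}\le C(n/e)^{-(n-1)/2}.$$
With signs depending only on $n$,
$$(a+b)(t,t)=\pm\omega_{n-1}\mathbb E[f(\gamma(t))\det Y],\qquad f=c_n\int_0^\infty e^{-r^2/2}\mathcal Be^{r[1]+[A]}dr,\tag{12}$$
$$a(t,\varphi)=\pm k_n\mathbb E\Big[\det Y\int_0^\infty re^{-r^2/2}\mathcal Be^{r[\alpha1-\beta U]+[A^\perp]}dr\Big],\tag{13}$$
$$b(t,0)=\pm k_n\cos t\;\mathbb E\Big[\det Y\int_0^\infty e^{-r^2/2}\mathcal Be^{r[U]+[A]}dr\Big].\tag{14}$$
For (12), note that $\sigma=\nu$ on the diagonal. In (13), $\sigma$ and its $\varphi$-derivative supply the directions $\nu$ and $\gamma'$, so $\mathcal B$ is taken in dimension $n-1$. In (14), only $\sigma$ can supply the direction $\nu$, which produces the factor $\cos t$.

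**Step 2: the integral of $a$ on the right of (11) is $o(1)$.** For $t=t_*\le\varphi\le\pi$, the numbers $\pi-\varphi$, $\varphi-t$ and $t$ are the angles of a possibly degenerate obtuse triangle. The law of sines gives $\alpha^2+\beta^2\le1$. Apply Lemma 7, Proposition 4 with $d=n-1$, and Lemma 8 to (13). This gives
$$|a(t_*,\varphi)|\le e^{o(n)}\sin^{n-1}t_*=o(1).$$

**Step 3: the integral of $b$ on the right of (11) is $o(1)$.** We have
$$b(t,0)=\pm\cos t\sum_{j\text{ odd},\,j<n}\mathbb E[\det Y\cdot F_j(U)],\qquad F_j(U)=k_n\,(j-1)!!\;\mathcal B\Big(\frac{[U]^j}{j!}e^{[A]}\Big).$$

To bound $F_j$, let $U$ be any symmetric matrix with $\|U\|_1\le\tau$. Work in an eigenbasis, with eigenvalues $u_i$. Put $w_i=((\operatorname{Ric}A)_{ii}/3)^{1/2}$, so that $\sum w_i\le n$. Restriction to a subspace does not increase the Ricci curvatures of $A$. So Proposition 5, applied to coordinate subspaces, gives
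$$|F_j(U)|\le k_n\,(j-1)!!\,(n-j+1)!!\;p_j,$$
where $p_j$ is the coefficient of $x^j$ in $\prod(w_i+x|u_i|)$.

For $x>0$ this product is at most $(1+x\tau/n)^n$. Taking $x=nj/((n-j)\tau)$ gives $p_j\le(\tau/j)^j(n/(n-j))^{n-j}$. By Stirling's formula and $(n/(n-j))^{n-j}\le e^j$,
$$|F_j(U)|\le Cn^{3/2}\Big(\frac{e\tau^2}{jn}\Big)^{j/2}.$$
For $j=2i+3$, the right side is at most $C\tau^3(\tau^2/2n)^i/i!$. Hence
$$|F_1(U)|\le Cn\tau,\qquad\sum_{j\ge3}|F_j(U)|\le C\tau^3e^{\tau^2/(2n)}.$$
By Lemmas 7 and 8, the terms with $j\ge3$ contribute at most
$$C\int_0^\pi|\cos t|\sin^{n-1}t\,dt=2C/n.$$

For $j=1$ we use the sign change of $\cos t$. Write $F_1(U)=n\operatorname{tr}(\Sigma U)$. Here $\|\Sigma\|\le C$, and $\Sigma$ depends only on the terminal vector $\gamma'(t)$. Put $\Xi_t=\det(1-K)\operatorname{tr}(\Sigma U)$. The contribution of $j=1$ is
$$\pm\int_0^{t_*}n\cos t\,\sin^{n-1}t\;\mathbb E\Xi_t\,dt.\tag{15}$$
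Lemma 7 gives $|\Xi_t|\le C\tau_1e^{\tau_0/e}$. Since $1.005/e<0.37$, Lemma 8 gives $\mathbb E|\Xi_t|^{1.005}\le C$.

We claim that $\mathbb E\Xi_t$ is continuous at $\pi/2$, uniformly in $n$ and $M$. By flow invariance, we may compute it using the segments $\gamma|_{[-t,0]}$. Then $\Sigma$ does not depend on $t$. Regard $K=K_t$ and $L=L_t$ as operators on $L^2([-t_*,0];\mathbb R^{n-1})$, extending their kernels by zero.

By Dirichlet monotonicity, $K_t$ increases with $t$. So $\|K_t-K_{t'}\|_1=|\operatorname{tr}K_t-\operatorname{tr}K_{t'}|$. The scalar weights defining $\operatorname{tr}K_t$ and $L_t$ vanish at $u=-t$, and are uniformly Lipschitz in $t\in[\pi/4,t_*]$. Thus, on the event $\int_{-t_*}^0q\le\Lambda$,
$$\|K_t-K_{\pi/2}\|_1+\|L_t^*\Sigma L_t-L_{\pi/2}^*\Sigma L_{\pi/2}\|_1\le C\Lambda|t-\pi/2|.$$

By Lemma 6, $\Xi_t=\partial_z|_{z=0}\det(1-K_t+zL_t^*\Sigma L_t)$. Fredholm determinants satisfy [Si, Theorem 3.4]
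$$|\det(1+X)-\det(1+X')|\le\|X-X'\|_1\,e^{1+\|X\|_1+\|X'\|_1}.$$
Cauchy's estimate in $z$ therefore gives $|\Xi_t-\Xi_{\pi/2}|\le Ce^{C\Lambda}|t-\pi/2|$ on this event. Its complement has probability at most $C/\Lambda$. By Hölder's inequality,
$$|\mathbb E\Xi_t-\mathbb E\Xi_{\pi/2}|\le Ce^{C\Lambda}|t-\pi/2|+C\Lambda^{-1/201}$$
for every $\Lambda\ge1$. This proves the claim.

The signed measure $n\cos t\sin^{n-1}t\,dt$ on $[0,t_*]$ has total variation at most $2$, which concentrates at $\pi/2$ as $n\to\infty$. Its total mass is $\sin^nt_*=o(1)$. Hence (15) is $o(1)$.

Steps 1–3 show that $\Delta=1+o(1)$.

**Step 4: comparison with the volume.** Let $\chi_*(p,p')=\sum(-1)^{\mathrm{ind}\,\gamma}$, where the sum is over geodesics from $p$ to $p'$ of length at most $t_*$. Proposition 4 gives $\omega_n|f|\le e^{o(n)}$. By (7) and (12),
$$|\Delta|=\omega_nV\,|\langle f(p')\chi_*\rangle|\le e^{o(n)}\,V\langle|\chi_*|\rangle.$$
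By (9),
$$|\chi_*|\le1+N_m+\#\{\mathrm{ind}<m,\ \text{length}>t_*\}+\#\{\mathrm{ind}\ge m,\ \text{length}\le t_*\}.$$

For each of the last three terms, $V$ times its mean is at most $e^{-cn}$:

- For $N_m$, this follows from (7) and (8).
- For the next term, the lengths lie in $(t_*,\pi]$. So (8) and the bound at index $0$ give at most $Cn^3\sin^{n/2}t_*$.
- For the last term, index at least $m$ forces $\tau_0\ge m$. Since $0.37-1/e>1/500$, Lemma 7 with $F=1$ and Lemma 8 give at most $Cne^{-m/500}$.

Therefore $1+o(1)\le e^{o(n)}(V+e^{-cn})$, and so $V\ge e^{-o(n)}$. This proves Proposition 10. ∎

**Proof of Theorem A.** The hypotheses give $\sec\ge\mathrm{Scal}/(n(n+2))$. By the theorem of [LMP] stated in §1, $M$ is a rational homology sphere or is homothetic to $\mathbb{CP}^{n/2}$. In the second case, the two curvature bounds fix the scale. In the first case, Proposition 10 gives $V\ge e^{-n/1000}$ for large $n$, and Proposition 9 shows that $M$ is homeomorphic to $S^n$.

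Finally, if (Y) holds globally, then $K_{\min}>0$, because $\mathrm{Scal}\ge n(n-1)K_{\min}$. After rescaling we have $\sec\ge1$ and $\mathrm{Scal}<n(n+2)$, which excludes $\mathbb{CP}^{n/2}$. ∎
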